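\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\sE}{\mathsf E}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\varepsilon}

\title[Polynomial bounds for polynomial corners]{From exponential to polynomial bounds: Corners along polynomials of distinct degrees in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_1,\dots,P_k$ be real polynomials of distinct degrees that vanish at the origin. We show that a subset of density $\delta$ of a suitably proportioned box in $\R^k$ contains a proportion at least $c\delta^C$ of the corners $x,\,x+P_1(t)\be_1,\dots,x+P_k(t)\be_k$. This gives a polynomial gap, the optimal type of bound, in Bourgain's nonlinear Roth theorem, in its planar version due to Christ, Durcik and Roos, and in their analogues in all dimensions. It also gives a power-law tail for multiple return times of commuting flows. The main ingredient is a multilinear smoothing inequality in hypergraph norms, whose gains at different scales can be multiplied.
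\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gap estimates for nonlinear patterns: context}

By the Lebesgue density theorem, a set of positive measure contains the pattern $x,\,x+t,\,x+t^2$ for all small $t$. The quantitative problem is to bound from below, in terms of the density $\delta$ alone, the number of such patterns and the largest admissible $t$, known as the \emph{gap}. It has been studied in three settings.

\begin{itemize}
\item (A) \emph{The line.} Bourgain \cite{Bo} obtained a gap $\exp(-\exp(\delta^{-C}))$ for $x,\,x+t,\,x+t^2$. Other three-point patterns were treated in \cite{DGR}. For $k$ polynomials of distinct degrees, Krause, Mirek, Peluse and Wright \cite{KMPW} proved at large scales the lower bound $\delta^{C\delta^{-2k-2}}$ for the normalized count.

\item (B) \emph{The plane.} Christ, Durcik and Roos \cite{CDR} obtained the gap $\exp(-\exp(\delta^{-C}))$ for $(x,y),\,(x+t,y),\,(x,y+t^2)$. More general curves were treated by Chen and Guo \cite{CG} and by Hsu and Lin \cite{HL}.

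\item (C) \emph{Higher dimensions.} Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} proved smoothing inequalities for corners with distinct degrees in $\R^k$ and $\Z^k$. Using them, Guo, Miao and Zhan \cite{GMZ} found monomial corners in subsets of $\{1,\dots,N\}^k$ of density $\delta$ when $N\ge\exp(\delta^{-C})$, extending \cite{PPS}.
\end{itemize}

To our knowledge, the bounds in the literature are at best exponential in a power of $1/\delta$, even for Bourgain's original pattern. We show that for measurable sets the correct dependence is polynomial, in every dimension.

\subsection{A brief outlook}

The usual proofs look for one scale at which the set is regular and apply a smoothing inequality there. The errors must be smaller than a power of $\delta$. One therefore inspects $\delta^{-C}$ scales, whereas a polynomial bound allows only $O(\log(1/\delta))$.

We work instead near each point $x$ of the set, and normalize the set separately on the $k$ coordinate lines through $x$. At any one scale, a smoothing inequality shows that the pattern is missing for only a small fraction of the points. This fraction does not depend on $\delta$. The task is to prove that the fractions belonging to different scales \emph{multiply}.

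The corresponding events are far from independent, because the section of the set by a line depends on all the digits of the other $k-1$ coordinates. We therefore prove a smoothing inequality that holds in the presence of an arbitrary weight. It is formulated in norms attached to products of symmetric groups.

\subsection{Main results}

Fix real polynomials $P_1,\dots,P_k$ with $P_i(0)=0$ and degrees $1\le d_1<\dots<d_k$. The constants $c,C>0$ may depend on these polynomials and may change from line to line. Let $\be_1,\dots,\be_k$ be the standard basis and let $Q_N:=\prod_i[0,N^{d_i})$. For $A\subset Q_N$ put
\[
D_A(x):=\frac1N\int_0^N\prod_{i=1}^k\one_A\big(x+P_i(t)\be_i\big)\,dt .
\]

\begin{theorem}\label{main}
For every $N\ge1$, every measurable $A\subset Q_N$ and every $\tau\ge1/N$,
\begin{equation}\label{maineq}
|\{x\in A:\ D_A(x)<\tau\}|\le C\,\tau^{c}\,|Q_N| .
\end{equation}
If the $P_i$ are monomials, then \eqref{maineq} holds for every $\tau>0$.
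\end{theorem}

Choosing $\tau$ so that the right side is $\delta|Q_N|/2$, we obtain the following.

\begin{corollary}\label{count}
Let $A\subset Q_N$ with $|A|\ge\delta|Q_N|$, and let $N\ge C\delta^{-C}$. Then
\[
\frac1{|Q_N|}\int_AD_A(x)\,dx\ge c\,\delta^{C},
\]
and $A$ contains $x,\,x+P_1(t)\be_1,\dots,x+P_k(t)\be_k$ for some $t\ge c\,\delta^CN$. For monomials this holds for all $N\ge1$.
\end{corollary}

The right side of \eqref{maineq} does not involve $A$. This leads to a multiple analogue of the tail bound in Kac's lemma.

\begin{corollary}\label{flows}
Let $(S_i^t)_{t\in\R}$, $1\le i\le k$, be commuting, jointly measurable, measure preserving flows on a probability space with measure $\mu$. For every measurable $A$, and for $N,\tau$ as in Theorem \ref{main},
\[
\mu\Big\{x\in A:\ \frac1N\int_0^N\prod_i\one_A\big(S_i^{P_i(t)}x\big)\,dt<\tau\Big\}\le C\tau^c .
\]
In particular, all $x\in A$ outside a set of measure $CN^{-c}$ admit a time $t\in[1,N]$ with $S_i^{P_i(t)}x\in A$ for every $i$.
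\end{corollary}

\begin{corollary}\label{others}
\textup{(i)} Let $v_1,\dots,v_k\in\R^m$. Every subset of $[0,1]^m$ of measure $\delta>0$ contains $x,\,x+t^{d_1}v_1,\dots,x+t^{d_k}v_k$ with $t\ge c\,\delta^C$, where the constants also depend on $m$ and the $v_i$.

\textup{(ii)} Let $r_1,\dots,r_k\in(0,1]$ be distinct rationals and let $\lfloor\cdot\rceil$ denote the nearest integer. If $A\subset\{1,\dots,M\}^k$ contains no pattern $x,\,x+\lfloor n^{r_1}\rceil\be_1,\dots,x+\lfloor n^{r_k}\rceil\be_k$ with $n$ a positive integer, then $\#A\le CM^{k-c}$, with constants depending on the $r_i$.
\end{corollary}

\begin{remark}[\textsf{Sharpness}]
In $[0,\delta)\times[0,1)^{k-1}$, every corner with $P_i(t)=t^{d_i}$ has $t\le\delta^{1/d_1}$. So the gap cannot be better than a power of $\delta$. The hypothesis on the degrees cannot simply be dropped, since for $P_1(t)=P_2(t)=t$ Behrend's construction rules out a polynomial bound. Our exponents are effective, but we do not compute them.
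\end{remark}

Our argument linearizes a curve on short intervals, and so it does not reach the following question.

\medskip
\noindent\textbf{Open Problem.} \emph{Is there a power saving in the integer theorem of \cite{GMZ}?}
\medskip

The proof is self-contained apart from textbook facts. Ideas taken from earlier work are credited where they are used.

\section{Prologue: flag hypergraphs and weighted norms}\label{prologue}

\subsection{Flag hypergraphs}

For us a hypergraph $H$ is a finite set of edges, each having one vertex of each type $1,\dots,k$.

For $I=\{i_1<\dots<i_n\}\subset\{1,\dots,k\}$ we define $F_I$ as follows. Its edges are the orderings of $\{0,\dots,n\}$. The vertex of type $i_r$ of an ordering is the set of its first $r$ entries. For $i\notin I$ there is a single vertex of type $i$, common to all edges.

The product $H\times H'$ has edges $(e,e')$. The vertex of type $i$ of $(e,e')$ is the pair formed by the vertices of type $i$ of $e$ and $e'$. A \emph{flag hypergraph} is a finite product of hypergraphs $F_I$.

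A transposition $\rho=(r\ s)$ in one factor acts on $H$. It exchanges the set $\mathcal E^+$ of edges in which $r$ precedes $s$ with its complement $\mathcal E^-$. A vertex that is not fixed by $\rho$ contains exactly one of $r,s$, so it lies only in edges of one of the two halves.

Let $X_1,\dots,X_k$ be probability spaces and $X:=\prod X_i$. Label the vertices independently, those of type $i$ by random points of $X_i$. Each edge $e$ then carries a point $z_e\in X$. For bounded $T\ge0$ on $X$ put
\[
\|T\|_H:=\Big(\E\prod_eT(z_e)\Big)^{1/p},\qquad p:=\text{the number of edges of }H .
\]
Suppose that $F,G\ge0$ depend only on the $z_e$ with $e\in\mathcal E^+$, and let $F^\rho,G^\rho$ be their mirror images. Conditioning on the fixed vertices and applying Cauchy--Schwarz gives
\begin{equation}\label{RP}
\big(\E\,FG^\rho\big)^2\le\E\,FF^\rho\cdot\E\,GG^\rho .
\end{equation}

The next lemma is a case of the theorem of Conlon and Lee \cite{CL} on reflection hypergraphs; see also Hatami \cite{Ha}. We include the short proof.

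\begin{lemma}\label{holder}
For bounded $T_e\ge0$ one has $\E\prod_eT_e(z_e)\le\prod_e\|T_e\|_H$. Consequently $\|\cdot\|_H$ is subadditive and $\|T\|_H\ge\int T$.
\end{lemma}

\begin{proof}
After adding small constants and normalizing, we may assume that all $\|T_e\|_H=1$. Choose a map $\chi$ from edges to edges that maximizes $\E\prod_eT_{\chi(e)}(z_e)$. Let $\phi$ be the identity on $\mathcal E^+$ and equal to $\rho$ on $\mathcal E^-$. By \eqref{RP}, $\chi\circ\phi$ is also a maximizer. A long enough composition of the maps $\phi$ belonging to the transpositions $(r\ \,r+1)$ sorts every ordering in every factor. Hence a constant map is a maximizer, and the maximum is $1$.

Subadditivity follows by expanding $\|T+T'\|_H^p$. The last claim follows by taking all but one of the $T_e$ equal to $1$.
\end{proof}

\subsection{Visible and hidden coordinates}

From now on $X_i=\T\times\Omega_i$, where $\T=\R/\Z\cong[0,1)$ and $\Omega_i$ is an arbitrary probability space. We write $z_i=(a_i,\omega_i)$, and call $a_i$ the \emph{visible} and $\omega_i$ the \emph{hidden} coordinate. All functions are measurable and everywhere defined.

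A bounded $T\ge0$ is an \emph{$H$-weight} if $\|T(a,\cdot)\|_H\le1$ for every $a\in\T^k$, the norm being taken on $\prod\Omega_i$. By Lemma \ref{holder}, for \emph{every} assignment of visible coordinates to the vertices,
\begin{equation}\label{mass}
\E_\omega\prod_eT(z_e)\le1 .
\end{equation}
Let $\nu_T$ be the measure on labellings with density $\prod_eT(z_e)$. Its mass is at most $1$. Define
\[
[f]_H:=\sup\{\|T|f|\|_H:\ T\text{ an $H$-weight}\}.
\]
This quantity is monotone and countably subadditive, and it is at most $\sup|f|$. For any edge $e$,
\begin{equation}\label{oneedge}
[f]_H^p\le\sup_T\int|f(z_e)|\,d\nu_T\qquad\text{if }|f|\le1 .
\end{equation}

We shall also need labellings with coupled visible coordinates. In $H_0\times H'$, the \emph{fiber} over a vertex $v'$ of $H'$ is the set of vertices $(v,v')$. A joint law of the visible coordinates is \emph{fibered} if each of them is uniform and different fibers are independent. Hidden coordinates always remain independent.

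\begin{lemma}[\textsf{Lifting}]\label{lift}
Let $T$ be an $(H_0\times H')$-weight, and let $\nu$ have density $\prod_eT(z_e)$ with respect to a fibered law. Fix edges $e_0$ of $H_0$ and $e'$ of $H'$. The labels in a fiber of type $i$ can be parametrized by a point of a space $X_i'=\T\times\Omega_i'$, whose visible coordinate is that of the vertex of $e_0$ in the fiber. Every function $f$ of the labels of $H_0\times\{e'\}$ then becomes a function on $\prod X_i'$, and
\[
\int|f|\,d\nu\le[f]_{H'} .
\]
\end{lemma}

\begin{proof}
Generate the other visible coordinates of a fiber from the distinguished one and an independent uniform variable. Let $\Omega_i'$ carry this variable and the hidden coordinates of the fiber. For an edge $e''$ of $H'$, let $T'_{e''}$ be the product of $T$ over $H_0\times\{e''\}$. It is an $H'$-weight by \eqref{mass}. Now apply Lemma \ref{holder} to $H'$.
\end{proof}

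\begin{observation}\label{enlarge}
Our estimates will be power decay bounds for $[f]_{H'}$, with $f$ bounded, that hold for all hidden spaces. By \eqref{oneedge} and Lemma \ref{lift}, they remain true for $H_0\times H'$ with a smaller exponent.
\end{observation}

\begin{observation}[\textsf{Twins}]\label{twins}
Suppose that $F_{\{i\}}$ is a factor of $H$. The transposition in this factor sends each vertex $b$ of type $i$ to a \emph{twin} $b^*$, and fixes all vertices of the other types. Let $G$ be the product of $T$ over the edges containing neither $b$ nor $b^*$. Put
\[
m(a):=\E_{\omega_b}\prod_{e\ni b}T(z_e)\Big|_{a_b=a},\qquad \bar m:=\int_\T m .
\]
The vertex $b^*$ has the same function $m$. Give $b$ and $b^*$ the same visible coordinate in \eqref{mass}. We find that, whatever the law of the other visible coordinates,
\begin{equation}\label{twin}
\E\,G\,\bar m^2\le\E\,G\,\|m\|_{L^2(\T)}^2\le1 .
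\end{equation}
\end{observation}

\section{The multiscale decomposition: Proof of Theorem \ref{main}}\label{multi}

\subsection{Statement of the key estimate}

Let $\beta_i$ be the leading coefficient of $P_i$. Fix $\varrho\in(0,\frac12]$ with $|\beta_i|(2\varrho)^{d_i}\le\frac18$ for all $i$. We call $\g=(\g_1,\dots,\g_k)$ \emph{admissible} if each $\g_i$ is a polynomial of degree $d_i$ with $\g_i(0)=0$, whose coefficients are within a small fixed distance of those of $\beta_i(\varrho t)^{d_i}$. The distance is chosen so that the leading coefficients have size $\approx1$ and, on $[1,2]$,
\begin{equation}\label{adm}
|\g_i|\le\tfrac14,\qquad|\g_i'|\approx1,\qquad|(\g_i'/\g_j')'|\approx1\quad(i\ne j).
\end{equation}
All estimates below are uniform in the admissible curve and in the spaces $\Omega_i$.

A \emph{line function in direction $i$} is a function $u_i(z;y)$ on $X\times\T$ that does not depend on $z_i$. Let $\sE_l$ denote averaging in $y$ over the dyadic arcs of length $2^{-l}$. For $I\subset\{1,\dots,k\}$ and an interval $U\subset[1,2]$, put
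\[
\Phi_U\big((u_i)_{i\in I}\big)(z):=\int_U\prod_{i\in I}u_i\big(z;a_i+\g_i(t)\big)\,dt .
\]

\begin{theorem}[\textsf{Weighted smoothing}]\label{smooth}
For every nonempty $I$ there are a flag hypergraph $H$ and $\sigma\in(0,1]$ with the following property. If $|u_i|\le1$ for all $i\in I$, and $\sE_lu_{i_0}=0$ for some $i_0\in I$, then
\[
[\Phi_U((u_i)_{i\in I})]_H\lesssim2^{-\sigma l}.
\]
\end{theorem}

In the rest of this section we deduce Theorem \ref{main}. Take $H$ and $\sigma$ for $I=\{1,\dots,k\}$. We will choose a large integer $l_0$, and then a small $\ep\in(0,\sigma/8k]$.

We may assume that $A$ is Borel. Rescale $Q_N$ to $[0,1)^k$. Let $J$ be the largest integer with $8^J\le c_0/\tau$, where $c_0\le\varrho/2$ is a small constant. We may assume $J\ge1$, as otherwise \eqref{maineq} is trivial.

A \emph{cell of generation $j$} is a product of dyadic intervals of lengths $4^{-d_ij}$. When such a cell is rescaled to $[0,1)^k$, the displacements $P_i(\varrho N4^{-j}t)$ become
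\[
\g_i^{(j)}(t):=(N4^{-j})^{-d_i}P_i(\varrho N4^{-j}t).
\]
These curves are admissible for $1\le j\le J$, because $4^J/N\le c_0$. For monomials they are admissible with no condition on $\tau$.

\subsection{Normalization along lines}

We use a dyadic form of Frostman's lemma. The idea of working where the Hausdorff content is nearly full appears in the work of Kuca, Orponen and Sahlsten \cite{KOS} on two-point patterns.

Let $S\subset[0,1)$ be the section of $A$ by a coordinate line, and let $n_*:=2d_kJ+1$. For a dyadic interval $K$ of length $2^{-n_*}$, put $h(K):=|S\cap K|/|K|$ and $g_K:=\one_{S\cap K}$. For a longer dyadic interval $K$ with halves $K',K''$, put
\[
h(K):=\min\Big\{1,\ 2^\ep\,\frac{h(K')+h(K'')}2\Big\},\qquad
g_K:=\frac{2h(K)}{h(K')+h(K'')}\,(g_{K'}+g_{K''}),
\]
with $0/0=0$. Rescale $K$ to $[0,1)$. By induction, $g_K$ is supported in $S$ and
\begin{equation}\label{frost}
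\int g_K=h(K),\qquad 0\le g_K\le2^{\ep n_*},\qquad\sE_lg_K\le2^{\ep l}\quad(l\ge0).
\end{equation}

Call $K$ \emph{saturated} if $h(K)=1$. Let $K_n(y)$ be the dyadic interval of length $2^{-n}$ containing $y$. Let $W_n(y)$ be the number of unsaturated intervals among $K_0(y),\dots,K_{n-1}(y)$. The definition of $h$ shows that $2^{\ep W_n}h(K_n)$ is a supermartingale. Hence
\begin{equation}\label{super}
\int_S2^{\ep W_{n_*}(y)}\,dy\le1 .
\end{equation}

Now let $x$ lie in a cell of generation $j$, and use the rescaled coordinates of that cell. Let $g_i(x;\cdot)$ be the function $g_K$ for the line through $x$ in direction $i$, where $K$ is the $i$-th side of the cell. We regard it as a function on $\T$. Within the cell it does not depend on $x_i$. Define
\[
\Phi_{j,l}(x):=\int_1^2\prod_{i=1}^k(\sE_lg_i)\big(x;x_i+\g_i^{(j)}(t)\big)\,dt,
\]
and let
\[
B_{j,l}:=\{x\in[0,1)^k:\ |\Phi_{j,l+1}(x)-\Phi_{j,l}(x)|>2^{-\sigma l/2}\}.
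\]
We say that the scale $j$ is \emph{bad} for $x$ if $x\in B_{j,l}$ for some $l\ge l_0$.

\subsection{The gains at different scales multiply}

For bounded $T\ge0$ on $[0,1)^k$, let $\Psi_j(T)$ be the largest $H$-norm of the rescaled restriction of $T$ to a cell of generation $j$. Lemma \ref{holder} gives
\begin{equation}\label{mono}
\int T\le\Psi_0(T)\le\Psi_1(T)\le\dots\le\sup T .
\end{equation}

\begin{lemma}\label{gain}
If $l_0$ is large enough, independently of $\ep$, then for $l\ge l_0$ and $1\le j\le J$,
\[
\Psi_j(\one_{B_{j,l}}T)\le2^{-\sigma l/4}\,\Psi_{j+l}(T).
\]
\end{lemma}

\begin{proof}
Fix a cell of generation $j$, and assume that $\Psi_{j+l}(T)=1$. Take $\Omega_i=[0,1)$, and map $X$ onto the rescaled cell by
\[
x_i=4^{-d_il}\big(\lfloor4^{d_il}a_i\rfloor+\omega_i\big).
\]
This map preserves measure. It turns $T$ into an $H$-weight and the $g_i$ into line functions.

The functions $\sE_lg_i$ and $\sE_{l+1}g_i$ are bounded by $2^{\ep(l+1)}$ and have $O(2^l)$ jumps. Also $|x_i-a_i|\le4^{-l}$. Replacing the arguments $x_i+\g_i^{(j)}(t)$ by $a_i+\g_i^{(j)}(t)$ therefore changes $\Phi_{j,l+1}-\Phi_{j,l}$ by $O(2^{\sigma l/8-l})$. After this replacement, the difference telescopes into $k$ terms, each with an input annihilated by $\sE_l$. Theorem \ref{smooth} gives
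\[
[\one_{B_{j,l}}]_H\lesssim2^{\sigma l/2}\,2^{\sigma l/8}\,(2^{-\sigma l}+2^{-l})\lesssim2^{-3\sigma l/8}.\qedhere
\]
\end{proof}

Call a sequence of pairs $(j_r,l_r)$ \emph{separated} if $1\le j_r\le J$, $l_r\ge l_0$ and $j_{r+1}\ge j_r+l_r$. For such a sequence, \eqref{mono} and repeated use of Lemma \ref{gain} give
\begin{equation}\label{product}
\Big|\bigcap_rB_{j_r,l_r}\Big|\le2^{-\frac\sigma4\sum_rl_r}.
\end{equation}

Put $\vartheta:=2^{-k-3}$, and suppose that $x$ has at least $\vartheta J$ bad scales. Let $j_1$ be the first one, and choose $l_1\ge l_0$ with $x\in B_{j_1,l_1}$. Let $j_2$ be the first bad scale with $j_2\ge j_1+l_1$, and continue in this way. We obtain a separated sequence with $\sum l_r\ge\vartheta J$. Summing \eqref{product} over all such sequences, we see that the set of these $x$ has measure at most
\begin{equation}\label{fewbad}
2^{-\sigma\vartheta J/8}\Big(1+\sum_{l\ge l_0}2^{-\sigma l/8}\Big)^J\le2^{-\sigma\vartheta J/16},
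\end{equation}
provided $l_0$ is large. We fix $l_0$ so that, in addition, $\sum_{l\ge l_0}2^{-\sigma l/2}\le\frac14$.

\subsection{Conclusion}

Call $j$ \emph{central} for $x$ if the rescaled position of $x$ in its cell of generation $j$ lies in $[\frac14,\frac34)^k$. These events involve different base $4$ digits, so they are independent. Each has probability $8\vartheta$. By Hoeffding's inequality, \eqref{super} and \eqref{fewbad}, every $x\in A$ outside a set of measure $C2^{-cJ}\lesssim\tau^{c/3}$ has
\begin{itemize}
\item at least $4\vartheta J$ central scales;
\item at most $\vartheta J/k$ unsaturated intervals on each of its $k$ coordinate lines;
\item at most $\vartheta J$ bad scales.
\end{itemize}
For such an $x$, choose a central scale $j\le J$ that is not bad and at which all $k$ sides of the cell are saturated.

The function $\sE_{l_0}g_i$ has mean $1$ and is at most $2^{\ep l_0}$. Hence it is at least $1-2^{l_0}(2^{\ep l_0}-1)$ everywhere. Choose $\ep$ so small that this forces $\Phi_{j,l_0}(x)\ge\frac34$, and that $k\ep(2d_k+1)\le1$. Since $j$ is not bad, bounded convergence gives
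\[
\int_1^2\prod_ig_i\big(x;x_i+\g_i^{(j)}(t)\big)\,dt=\lim_{l\to\infty}\Phi_{j,l}(x)\ge\tfrac12 .
\]
Since $j$ is central, the arguments stay in $[0,1)$. By \eqref{frost}, the set of $t\in[1,2]$ for which all $k$ points lie in $A$ has measure at least $2^{-J-1}$. In the original coordinates this says that $D_A(x)\ge\frac\varrho2\,8^{-J}\ge\tau$. Theorem \ref{main} follows.\qed

\section{The analysis of a single scale: Proof of Theorem \ref{smooth}}\label{single}

We expand the inputs in local Fourier series, split them into sparse and uniform parts, and reduce the sparse part to the size of a correlation set. Schemes of this kind are used in Lie's LGC method \cite{Lie,GL} and by Christ \cite{Ch} and Christ, Durcik and Roos \cite{CDR}. Here the uniform part is handled by induction on the number of inputs. For the sparse part we need the following estimate, which is proved in Sections \ref{weighted} and \ref{unweighted}.

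\begin{proposition}[\textsf{Correlation set}]\label{corr}
For every nonempty $I$ there is a flag hypergraph $H$ with the following property. Let $\theta_i$, $i\in I$, be real line functions, and write $\theta_i[z,t]:=\theta_i(z;a_i+\g_i(t))$. For $M\ge1$ put
\[
\mathcal C_M(z):=\Big\{t\in[1,2]:\ \Big|\sum_{i\in I}\g_i'(t)\,\theta_i[z,t]\Big|\le1,\ \ \max_{i\in I}|\theta_i[z,t]|\ge M\Big\}.
\]
Then $\big[\,|\mathcal C_M(\cdot)|\,\big]_H\lesssim M^{-c}$.
\end{proposition}

We prove Theorem \ref{smooth} by induction on $|I|$. If $|I|=1$, the input has a primitive of size at most $2^{-l}$, and integration by parts gives $|\Phi_U|\lesssim2^{-l}$.

Let $|I|\ge2$. Let $H$ be the product of all the $F_{\{i\}}$, the hypergraph of Proposition \ref{corr}, and the hypergraphs of Theorem \ref{smooth} for the proper subsets of $I$. We use Observation \ref{enlarge} without further comment.

Write $\Phi_U(u)=\sum_{l'\ge l}\big(\Phi_U(\sE_{l'+1}u)-\Phi_U(\sE_{l'}u)\big)$ and telescope each term. This reduces matters to inputs that are constant on the dyadic arcs of length $1/\lambda$, where $\lambda:=2^{l+1}$. Put
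\[
L:=2^{\lfloor\kappa l\rfloor},\qquad R:=\lambda/L,
\]
where $\kappa>0$ is a small constant. We may assume that $l$ is large, so that $L\ge2$ and $R\ge L^6$.

\medskip
\noindent\textbf{Step I: The sparse--uniform decomposition.}
\medskip

On each dyadic arc $K$ of length $1/R$, expand
\[
u_i(z;y)=\sum_{\zeta\in R\Z}c_\zeta\exp(2\pi\mathrm i\zeta y).
\]
Then $\sum|c_\zeta|^2\le1$ and $|c_\zeta|\lesssim\lambda/|\zeta|$. For $i=i_0$, the condition $\sE_lu_{i_0}=0$ also gives $|c_\zeta|\lesssim|\zeta|/\lambda$.

Let $\eta_i\in[L^{-1/3},1]$ be a threshold. Let $u_i^\sharp$ consist, on each arc, of the terms with $|c_\zeta|>\eta_i$, and let $u_i^\flat:=u_i-u_i^\sharp$. There are at most $\eta_i^{-2}$ such terms on each arc, and $|u_i^\sharp|\le\eta_i^{-1}$. Both parts have total variation $O(\lambda L^2)$ in $y$.

\medskip
\noindent\textbf{Step II: The uniform component.}
\medskip

\noindent\textbf{Claim.} \emph{Let $i\in I$ and $\eta\in[1/L,1]$. Suppose that all inputs have total variation $O(\lambda L^2)$, that $|u_q|\le1$ for $q\ne i$, and that $|u_i|\lesssim L$. Suppose also that on every arc the coefficients of $u_i$ satisfy $\sum|c_\zeta|^2\le1$ and $\sup|c_\zeta|\le\eta$. Then $[\Phi_U]_H\lesssim\eta^c$.}
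\medskip

We have $|\Phi_U|\lesssim1$. By \eqref{oneedge} it is enough to estimate $\Lambda:=\int|\Phi_U(z)|\,d\nu_T$, where $T$ is an $H$-weight and $z$ is the label of a fixed edge.

\smallskip
\noindent\textsf{Step II.1. Removing one input.} Choose $j\in I\setminus\{i\}$. Let $b$ be the vertex of type $j$ of our edge, and let $z^*$ be the label of the edge in which $b$ is replaced by its twin. Write $|\Phi_U|$ as $\Phi_U$ times a unimodular function of $z$, and change variables from $t$ to $y=a_j+\g_j(t)$. The factor $u_j(z;y)$ now does not depend on the label of $b$.

Integrating out $b^*$ produces the factor $\bar m$ of Observation \ref{twins}. Apply Cauchy--Schwarz with the weight $G$. The outer variables are $y$, the arc of length $1/R$ containing $a_j$, and the labels of all vertices other than $b,b^*$. One of the two factors is at most $\E\,G\bar m^2\le1$. Expanding the other, we obtain
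\begin{equation}\label{CS}
\Lambda^2\le\int\Big|\int\prod_{q\ne j}u_q\big(z;a_q+\g_q(t)\big)\,\overline{u_q\big(z^*;a_q+\g_q(t^*)\big)}\,\frac{dt}{|\g_j'(t^*)|}\Big|\,d\nu' .
\end{equation}
Here $\nu'$ is defined like $\nu_T$, except that $a_j$ and $a_j^*$ are independent points of one random arc of length $1/R$. This law is fibered with respect to the factor $H_0=F_{\{j\}}$. With $s:=a_j-a_j^*$, the time $t^*$ is defined by $\g_j(t^*)=\g_j(t)+s$. The inner integral is over those $t\in U$ for which such a $t^*\in U$ exists.

\smallskip
\noindent\textsf{Step II.2. Linearization.} Put $\varphi_q:=\g_q'/\g_j'$. Partition $U$ into at most $L^6$ intervals $V$ of length at most $L^{-6}$, and choose $t_V\in V$. For $t\in V$,
\[
\g_q(t^*)=\g_q(t)+s\,\varphi_q(t_V)+O(L^{-6}/R).
\]
By the bound on the total variations, dropping the last term changes the inner integral by $O(L^2\cdot\lambda L^2\cdot L^{-6}/R)=O(1/L)$. Freezing the Jacobian on $V$ costs less. So does restoring the set of $t$, of measure $O(1/R)$, for which $t^*$ does not exist. The inner integral in \eqref{CS} is therefore
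\[
\lesssim\frac1L+\sum_V\big|\Phi_V\big((v_q^V)_{q\ne j}\big)\big|,\qquad
v_q^V(y):=u_q(z;y)\,\overline{u_q\big(z^*;y+s\,\varphi_q(t_V)\big)} .
\]

The $v_q^V$ are line functions on the lifted space of Lemma \ref{lift}, and there are only $|I|-1$ of them. Write $\sE:=\sE_{\log_2R}$. By that lemma and the induction hypothesis, replacing each $v_i^V$ by $\sE v_i^V$ costs in total $O(L^8R^{-c})$ in $L^1(\nu')$. This is $O(1/L)$ if $\kappa$ is small. Hence
\begin{equation}\label{Gamma}
\Lambda^2\lesssim\frac1L+\int\Gamma\,d\nu',\qquad
\Gamma:=\sum_V\int_V\big|\sE v_i^V\big|\big(a_i+\g_i(t)\big)\,dt .
\end{equation}

\smallskip
\noindent\textsf{Step II.3. Using the curvature.} We have $\Gamma\lesssim1$, and $\Gamma$ depends on the labels of type $i$ only through $a_i$. Put
\[
\mathcal A(h):=\frac1R\sum_K\Big|R\int_Ku_i(z;y)\,\overline{u_i(z^*;y+h)}\,dy\Big|^2 .
\]
This function has Lipschitz constant $O(\lambda L^3)$. Since $|\varphi_i'|\approx1$ by \eqref{adm},
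\[
\int_\T\Gamma^2\,da_i\lesssim\sum_V|V|\,\mathcal A\big(s\,\varphi_i(t_V)\big)\lesssim\frac1L+\frac1{|s|}\int_{|h|\lesssim1/R}\mathcal A(h)\,dh .
\]
By H\"older's inequality, for every real $\xi$,
\[
\big|R\,\widehat{u_i\one_K}(\xi)\big|\lesssim\sum_\zeta\frac{|c_\zeta|}{1+|\zeta-\xi|/R}\lesssim\|c\|_{\ell^4}\le\eta^{1/2}.
\]
Plancherel's theorem then bounds the integral of $\mathcal A$ by $O(\eta/R)$. Thus $\|\Gamma\|_{L^2(da_i)}\lesssim\eta^{1/4}$ whenever $R|s|\ge\eta^{1/2}$.

Apply Observation \ref{twins} to the vertex of type $i$. The range $R|s|\ge\eta^{1/2}$ contributes to \eqref{Gamma} at most $C\eta^{1/4}\,\E\,G\bar m\|m\|_2\lesssim\eta^{1/4}$. By \eqref{mass}, the range $R|s|<\eta^{1/2}$ contributes $O(\eta^{1/2})$. We conclude that $\Lambda\lesssim\eta^{1/8}$, which proves the Claim.

\medskip
\noindent\textbf{Step III: The sparse component.}
\medskip

Enumerate the frequencies of $u_i^\sharp$ on each arc. This writes $\Phi_U(u^\sharp)$ as a sum of at most $\prod\eta_i^{-2}$ terms. In each term, every input is on each arc a single exponential, with a coefficient of modulus at most $1$ and a frequency $\zeta_i(z;y)$. Where the coefficient for $i_0$ is nonzero, we have $|\zeta_{i_0}|\gtrsim\eta_{i_0}\lambda\ge L^{2/3}R$.

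Fix $z$. Split $U$ into $O(R)$ intervals on which none of the arcs changes. On each of them the phase $\sum\zeta_i\g_i(t)$ is a polynomial of bounded degree. By the first derivative test, the part of the interval where $|\sum\zeta_i\g_i'|>L^{1/3}R$ contributes $O(L^{-1/3}R^{-1})$. With $\theta_i:=\zeta_i/(L^{1/3}R)$, our term is therefore
\[
\lesssim L^{-1/3}+|\mathcal C_{cL^{1/3}}(z)| .
\]
Proposition \ref{corr} gives $[\Phi_U(u^\sharp)]_H\lesssim L^{-c}\prod_i\eta_i^{-2}$.

\medskip
\noindent\textbf{Step IV: Choice of the thresholds.}
\medskip

Replace the inputs by their sparse parts one at a time, in increasing order of $i$. Steps II and III give
\[
[\Phi_U(u)]_H\lesssim\sum_{i\in I}\eta_i^{c}\prod_{q<i}\eta_q^{-1}+L^{-c}\prod_{i\in I}\eta_i^{-2}.
\]
Take $\eta_i=L^{-\kappa_i}$, where the last $\kappa_i$ is small and each of the others is much smaller than its successor. The right side is then bounded by a negative power of $L$. This proves Theorem \ref{smooth}.\qed

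\section{The analysis of the correlation set, I: removing the hidden coordinates}\label{weighted}

In this section and the next, a parameter $\eta\in(0,1]$ is given. A quantity is \emph{large} if it is at least $(\eta/2)^{C}$, and \emph{moderate} if its modulus is at most $(2/\eta)^{C}$. A set is large if its measure is. The exponent $C$ increases a bounded number of times in each proof.

We deduce Proposition \ref{corr} from the following unweighted statement.

\begin{proposition}\label{plain}
Let $0\le n\le k$, and let $\theta_1,\dots,\theta_n,\xi_{n+1},\dots,\xi_k$ be real functions on $\T^k$. Suppose that
\begin{equation}\label{rel}
\Big|\sum_{i\le n}\g_i'(t)\,\theta_i\big(a+\g_i(t)\be_i\big)+\sum_{i>n}\g_i'(t)\,\xi_i(a)\Big|\le1
\end{equation}
on a set $E\subset\T^k\times[1,2]$ with $|E|\ge\eta$. Then all the values $\theta_i(a+\g_i(t)\be_i)$ and $\xi_i(a)$ are moderate on a subset of $E$ of measure at least $|E|/2$.
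\end{proposition}

We prove Proposition \ref{corr} by induction on $n=|I|$. For $n=1$, the set $\mathcal C_M$ is empty once $M$ exceeds a constant. Let $n\ge2$. To simplify notation we take $I=\{1,\dots,n\}$.

Let $H=F_I\times H'$, where $H'$ is the product of all the $F_{\{i\}}$ and of the hypergraphs of Proposition \ref{corr} for the proper subsets of $I$. Fix an edge $e'$ of $H'$, and consider the following edges of $F_I\times\{e'\}$:
\[
c_j:=(0,2,3,\dots,j,1,j+1,\dots,n),\qquad1\le j\le n .
\]
Thus $c_1=(0,1,\dots,n)$. Let $\psi$ be the transposition $(0\ 1)$ in $F_I$. We shall use three facts.
\begin{itemize}
\item[(a)] For $j\ge2$, the edges $c_{j-1}$ and $c_j$ differ only in the vertex of type $j$. The transposition $(1\ j)$ exchanges them, and $c_1,\dots,c_{j-1}$ lie in the same half for this transposition.
\item[(b)] The edges $c_1$ and $\psi c_1$ differ only in the vertex of type $1$.
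\item[(c)] All the $c_j$ lie in the half $\mathcal E^+$ for $\psi$. None of the vertices $b_1,\dots,b_n$ of $c_n$ of types $1,\dots,n$ is fixed by $\psi$.
\end{itemize}

Fix an $H$-weight $T$, and put $\eta:=\int|\mathcal C_M(z_{c_1})|\,d\nu_T$. We may assume $\eta>0$. By \eqref{oneedge}, it suffices to show that $M$ is moderate.

The plan is to show that the $\theta_i$ take nearly the same values on $c_n$ and on $\psi c_n$. These two edges are conditionally independent given the vertices fixed by $\psi$. The values can therefore be predicted without knowing the hidden coordinates of $b_1,\dots,b_n$.

\medskip
\noindent\textbf{Step I: Constructing chains.}
\medskip

Write $a_i^j$ for the visible coordinate of type $i$ on $c_j$. Given a labelling, a \emph{chain of length $r$} is a tuple $(t_1,\dots,t_r)$ such that $t_j\in\mathcal C_M(z_{c_j})$ for all $j\le r$, and
\begin{equation}\label{chain}
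a_j^{j-1}+\g_j(t_{j-1})=a_j^j+\g_j(t_j)\ \text{ in }\T,\qquad2\le j\le r .
\end{equation}
By \eqref{adm}, the visible coordinates and any one $t_j$ determine the other times, through injective maps with derivatives of size $\approx1$.

We claim that, for each $r\le n$, the set of pairs (labelling, $t_r$) that belong to a chain of length $r$ is large for $\nu_T\otimes dt$. This holds for $r=1$. Suppose it holds for $r-1$. Let $f_y$ be the indicator of the event that there is a chain of length $r-1$ with $a_r^{r-1}+\g_r(t_{r-1})=y$. For $\rho=(1\ r)$, fact (a) and \eqref{RP} give
\[
\iint f_yf_y^\rho\,d\nu_T\,dy\ge\Big(\iint f_y\,d\nu_T\,dy\Big)^2 .
\]
If $f_y^\rho=1$, there is $t_r\in\mathcal C_M(z_{c_r})$ with $a_r^r+\g_r(t_r)=y$. So the chain extends, and the claim follows. From now on $t:=t_n$.

\medskip
\noindent\textbf{Step II: Truncation.}
\medskip

Let $a\in\T^n$ be the visible coordinates of $b_1,\dots,b_n$. Let $w$ consist of the labels of the vertices fixed by $\psi$, together with the visible coordinates of the remaining vertices of $\mathcal E^+$ other than the $b_i$. Let $\E^+$ denote integration over the hidden coordinates of all non-fixed vertices of $\mathcal E^+$. Suppressing $w$, put
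\[
\Pi:=\prod_{e\in\mathcal E^+}T(z_e),\qquad Z(a):=\E^+\Pi,\qquad Z_i(a):=\int_\T Z(a)\,da_i .
\]
Let $Z_0$ be the conditional expectation of $\Pi$ given the labels of the fixed vertices. Integrating out the other half of $H$ produces the factor $Z_0$. By Jensen's inequality and \eqref{mass},
\begin{equation}\label{Z}
\E Z_0^2\le\E Z_i^2\le\E Z^2\le1 .
\end{equation}

Let $m_i$ be the function of Observation \ref{twins} for $b_i$. For any $K\ge1$, \eqref{twin} and \eqref{Z} give
\begin{align*}
\nu_T\{m_i(a_i)>K\bar m_i\}&=\E\,G\,\bar m_i\int_\T m_i\one_{m_i>K\bar m_i}\le1/K,\\
\nu_T\{Z_i>KZ_0\}&=\E\,Z_0Z_i\one_{Z_i>KZ_0}\le1/K .
\end{align*}
Let $\mathcal G$ be the set of pairs (labelling, $t$) such that $t$ ends a chain of length $n$ and
\begin{equation}\label{trunc}
m_i(a_i)\le K\bar m_i,\qquad Z_i\le KZ_0\qquad(1\le i\le n).
\end{equation}
For a suitable moderate $K$, the set $\mathcal G$ is large. By (c), it depends only on $t$ and the labels of $\mathcal E^+$.

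For $v\in\Z^n$ put
\[
Z(a,t,v):=\E^+\Big(\Pi\,\one_{\mathcal G}\prod_{i\le n}\one_{\lfloor\theta_i[z_{c_n},t]\rfloor=v_i}\Big).
\]
Then $\E\,Z_0\sum_vZ(a,t,v)$ is large, where $\E$ now includes integration in $t$. By Cauchy--Schwarz and \eqref{Z},
\begin{equation}\label{sym}
\E\Big(\sum_vZ(a,t,v)\Big)^2\quad\text{is large.}
\end{equation}

\medskip
\noindent\textbf{Step III: Propagating agreement along the chain.}
\medskip

Define $\nu^{\rm sym}$ like $\nu_T$, except that every vertex has the same visible coordinate as its image under $\psi$. This law is fibered with respect to the factor $H_0=F_I$. The quantity in \eqref{sym} is the measure of $\mathcal G\cap\mathcal G^\psi$ for $\nu^{\rm sym}\otimes dt$. On this set the two chains have the same times $t_j$.

Put
\[
\theta_i^j(y):=\theta_i(z_{c_j};y)-\theta_i(z_{\psi c_j};y),\qquad\delta_i^j:=\theta_i^j\big(a_i^j+\g_i(t_j)\big).
\]
Subtracting the relations on $c_j$ and on $\psi c_j$ gives
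\begin{equation}\label{diff}
\Big|\sum_{i\le n}\g_i'(t_j)\,\delta_i^j\Big|\le2 .
\end{equation}
We show by induction on $j$ that all the $\delta_i^j$ are moderate on a large subset of $\mathcal G\cap\mathcal G^\psi$.

By (b) we have $\delta_1^1=0$. For $j\ge2$, fact (a) and \eqref{chain} give $\delta_j^j=\delta_j^{j-1}$. So in either case $\delta_j^j$ is moderate on the large set obtained so far. By \eqref{diff}, on this set
\[
\Big|\sum_{i\ne j}\g_i'(t_j)\,\delta_i^j\Big|\le M'
\]
for some moderate $M'\ge1$.

This relation involves only $n-1$ functions. The $\theta_i^j$ are line functions on the lifted space of Lemma \ref{lift}, with $e_0=c_j$. Apply that lemma and the induction hypothesis for $I\setminus\{j\}$ to the functions $\theta_i^j/M'$, and change variables from $t$ to $t_j$. We find that the part of our set where $\max_{i\ne j}|\delta_i^j|\ge M'M''$ has measure $O(M''^{-c})$. For a suitable moderate $M''$, this is less than half of the set. This completes the induction on $j$.

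For $j=n$ we conclude that $\E\sum Z(a,t,v)Z(a,t,v')$ is large, where the sum is over pairs $v,v'$ at a moderate distance. Put $Z^*(a,t):=\max_vZ(a,t,v)$. Since $\sum_vZ(a,t,v)\le Z(a)$, it follows that $\E\,Z^*Z$ is large. By \eqref{Z}, so is $\E(Z^*)^2$. Using \eqref{Z} once more, we can fix $w$ such that
\begin{equation}\label{popular}
\iint Z^*(a,t)^2\,da\,dt>(\eta/2)^CZ_0^2 .
\end{equation}

\medskip
\noindent\textbf{Step IV: Extracting an unweighted solution.}
\medskip

For $y\in\T$, define a probability distribution on $\Z$ by
\[
\pi_i(v_i\mid a,y):=\frac1{Z_i(a)}\int_\T\E^+\Big(\Pi\,\one_{\lfloor\theta_i(z_{c_n};y)\rfloor=v_i}\Big)\,da_i .
\]
If $Z_i(a)=0$, take the point mass at $0$. This distribution does not depend on $a_i$.

In the definition of $Z(a,t,v)$, keep only the condition on $v_i$ and the conditions \eqref{trunc} with index $i$. Integrate first in the hidden coordinate of $b_i$, on which none of these conditions depends. This produces the factor $m_i(a_i)\le K\bar m_i$. Therefore
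\begin{equation}\label{dom}
Z(a,t,v)\le K^2Z_0\,\pi_i\big(v_i\mid a,\,a_i+\g_i(t)\big).
\end{equation}
Together with \eqref{popular}, this shows in particular that $Z_0>0$.

Let $\alpha_1,\dots,\alpha_n$ be independent and uniform in $(0,1)$. For $x\in\T^n$, let $\tilde\theta_i(x)$ be the $\alpha_i$-quantile of $\pi_i(\cdot\mid x,x_i)$. By \eqref{dom}, the vector $(\tilde\theta_i(a+\g_i(t)\be_i))_{i\le n}$ equals a given $v$ with probability at least $(Z(a,t,v)/K^2Z_0)^n$. By \eqref{popular} and Jensen's inequality, there is a choice of the $\alpha_i$ for which this vector satisfies $Z(a,t,v)>0$ on a large set of $(a,t)$. On that set
\[
\Big|\sum_i\g_i'(t)\,\tilde\theta_i\big(a+\g_i(t)\be_i\big)\Big|\lesssim1,\qquad\max_i\big|\tilde\theta_i\big(a+\g_i(t)\be_i\big)\big|\ge M-1 .
\]
Apply Proposition \ref{plain}, taking the functions with indices outside $I$ to be zero. It shows that $M$ is moderate. This proves Proposition \ref{corr}.\qed

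\section{The analysis of the correlation set, II: Proof of Proposition \ref{plain}}\label{unweighted}

We use Bergelson's PET induction \cite{Be}, with an invariant like that of the nice families of Chu, Frantzikinakis and Host \cite{CFH}. This is followed by a degree lowering argument in the manner of Peluse \cite{Pe}.

It suffices to find \emph{one} point of $E$ at which all values are moderate, since this can then be applied to the subset where they are not. By the Remez inequality, a polynomial of bounded degree that is moderate on a large subset of $[1,2]$ has moderate coefficients. As the $\g_i'$ have distinct degrees, this settles the case $n=0$.

Let $n\ge1$, and assume the proposition for $n-1$. Put
\[
Y_t:=\{a+\g_n(t)\be_n:(a,t)\in E\},\qquad F:=\int_1^2\one_{Y_t}\,dt,\qquad Y:=\{F\ge\eta/2\}.
\]
The part of $E$ on which $a+\g_n(t)\be_n\in Y$ has measure at least $\eta/2$. For $h\in\T^s$, write
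\[
\Delta_hf(x):=\sum_{\alpha\in\{0,1\}^s}(-1)^{|\alpha|}f\big(x+(\alpha\cdot h)\be_n\big).
\]

\medskip
\noindent\textbf{Step I: Reduction to linear shifts.}
\medskip

Let $D:=d_k$. A \emph{system} consists of the following data.
\begin{itemize}
\item A finite set $\mathcal P\ni0$ of polynomial maps $\R\to\R^k$ of degree at most $D$, with bounded coefficients, that vanish at $0$.
\item A nonzero member $P_*$ of maximal degree. For every other $P\in\mathcal P$, the leading coefficient of $P_*-P$ is required to be a multiple of $\be_n$ of large modulus.
\item Functions $\Theta_P(x,t)$ that are polynomials of degree less than $D$ in $t$, with $\Theta_{P_*}(x,t)=\g_n'(t)\theta_n(x)$.
\item A large set $E'\subset\T^k\times[1,2]$ on which
\begin{equation}\label{sys}
\Big|\sum_{P\in\mathcal P}\Theta_P\big(a+P(t),t\big)\Big|\lesssim1\qquad\text{and}\qquad a+P_*(t)\in Y .
\end{equation}
\end{itemize}
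Relation \eqref{rel} gives a system with $\mathcal P=\{0,\g_1\be_1,\dots,\g_n\be_n\}$ and $P_*=\g_n\be_n$.

Suppose that $\deg P_*\ge2$. By $D$ applications of Cauchy--Schwarz, the set of $(a,t,h)$ with $h\in[-1,1]^D$ and $(a,t+\alpha\cdot h)\in E'$ for all $\alpha\in\{0,1\}^D$ is large. The alternating sum of \eqref{sys} over $\alpha$ annihilates $\Theta_0$. What remains is a relation of the same form for the maps
\[
P^\alpha(t):=P(t+\alpha\cdot h)-P(\alpha\cdot h),\qquad P\in\mathcal P\setminus\{0\},
\]
in which we add up the terms that belong to equal maps.

Let $\alpha\ne0$ and $h':=\alpha\cdot h$. Up to a constant,
\[
(P_*-P^\alpha)(t)=(P_*-P)(t+h')-\big(P_*(t+h')-P_*(t)\big).
\]
The second term has degree $\deg P_*-1\ge1$, and its leading coefficient is $h'$ times a large multiple of $\be_n$. The first term is zero, or has a leading coefficient that is a large multiple of $\be_n$ and does not depend on $h'$. So the leading coefficient of $P_*-P^\alpha$ is a large multiple of $\be_n$, unless $h'$ lies in a very short interval. Fix an $h$ that avoids these intervals and for which the set of $(a,t)$ is large. Then no other term merges with that of $P_*$.

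Next choose a map $Q\ne P_*$ among the $P^\alpha$, as follows. If some of them have a leading term different from that of $P_*$, take one of least degree among those. Otherwise take one that maximizes $\deg(P_*-Q)$. Substituting $a-Q(t)$ for $a$ gives a new system, with maps $P^\alpha-Q$ and distinguished map $P_*-Q$.

Let $w_d$ be the number of distinct leading coefficients among the maps of degree $d$. The vector $(w_D,\dots,w_1)$ is unchanged by the shifts, and it decreases lexicographically when $Q$ is subtracted. The number of maps grows by a factor of at most $2^D$ at each step. Hence, after a number of steps bounded in terms of $k$ and $D$, we reach a system with $\deg P_*=1$.

\medskip
\noindent\textbf{Step II: An iterated difference of $\theta_n$ is moderate.}
\medskip

Now every map has the form $P(t)=\mu t\be_n$, and $|\mu_*-\mu|$ is large for $P\ne P_*$. For each $\mu\ne\mu_*$, apply Cauchy--Schwarz $D$ times along the shifts $(a,t)\mapsto(a-\mu h\be_n,t+h)$, and take the alternating sum. This annihilates $\Theta_P$.

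Let $s:=D(\#\mathcal P-1)$, and let $\mu_1,\dots,\mu_s$ be the slopes used. Put $x:=a+\mu_*t\be_n$ and $\tilde h_r:=(\mu_*-\mu_r)h_r$. For a large set of $(x,t,h)$, all points $x+(\alpha\cdot\tilde h)\be_n$ lie in $Y$ and
\[
\Big|\sum_{\alpha\in\{0,1\}^s}(-1)^{|\alpha|}\g_n'(t+\alpha\cdot h)\,\theta_n\big(x+(\alpha\cdot\tilde h)\be_n\big)\Big|\lesssim1 .
\]
The sum is a polynomial in $t$. Its coefficient of $t^{d_n-1}$ is a multiple of $\Delta_{\tilde h}\theta_n(x)$ by a factor of size $\approx1$. Hence, for a large set of $(x,\tilde h)\in\T^k\times\T^s$, all these points lie in $Y$ and $|\Delta_{\tilde h}\theta_n(x)|\le M_1$, where $M_1\ge1$ is moderate.

We next move these cubes into the individual sets $Y_t$. Let $\|\cdot\|_{U^s}$ be the Gowers seminorm on $\T^k$ along $\T\be_n$. Let $\upsilon$ be a centered Gaussian variable of variance $M_1^{-2}$. For $g\ge0$,
\[
\E_\upsilon\big\|g\exp(\mathrm i\upsilon\theta_n)\big\|_{U^s}^{2^s}=\iint\exp\Big(-\frac{(\Delta_h\theta_n(x))^2}{2M_1^2}\Big)\prod_\alpha g\big(x+(\alpha\cdot h)\be_n\big)\,dx\,dh .
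\]
This quantity is large for $g=F$. It is convex in $g$, so its average over $g=\one_{Y_t}$, $t\in[1,2]$, is also large. We have proved the following statement.

\smallskip
$(\ast_s)$ \emph{For a large set of $(a,t,h)$ with $h\in\T^s$, all the points $(a+(\alpha\cdot h)\be_n,t)$ lie in $E$, and $\Delta_h\theta_n(a+\g_n(t)\be_n)$ is moderate.}

\medskip
\noindent\textbf{Step III: Lowering the degree.}
\medskip

We show that $(\ast_s)$ implies $(\ast_{s-1})$ for every $s\ge1$. Write $h=(h',h_s)$, and replace $h_s$ by the variable $y:=a_n+\g_n(t)+h_s\in\T$. For a large set of $(h',y)$, the corresponding set of $(a,t)$ is large.

Fix such a pair $(h',y)$. Let $\xi_n(a)$ be the value of $\Delta_{h'}\theta_n$ at the point obtained from $a$ by replacing $a_n$ with $y$. On our set of $(a,t)$, it differs from $\Delta_{h'}\theta_n(a+\g_n(t)\be_n)$ by a moderate amount. The alternating sum of \eqref{rel} then shows that
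\[
\sum_{i<n}\g_i'(t)\,(\Delta_{h'}\theta_i)\big(a+\g_i(t)\be_i\big)+\g_n'(t)\,\xi_n(a)+\sum_{i>n}\g_i'(t)\,\Delta_{h'}\xi_i(a)
\]
is moderate there. Divide by a moderate number and apply the induction hypothesis. It follows that $\xi_n(a)$ is moderate on half of the set. This proves $(\ast_{s-1})$.

Finally, $(\ast_0)$ says that $\theta_n(a+\g_n(t)\be_n)$ is moderate on a large subset of $E$. One more application of the induction hypothesis, with $\xi_n=0$, gives a point of this subset at which all values are moderate. This proves Proposition \ref{plain} and completes the proof of Theorem \ref{main}.\qed

\section{Epilogue: commuting flows and integer patterns}

\begin{proof}[Proof of Corollary \ref{flows}]
Write $S^s:=S_1^{s_1}\cdots S_k^{s_k}$, and let $B$ be the set to be estimated. For each $x$ put $A_x:=\{s\in Q_N:S^sx\in A\}$. If $s\in Q_N$ and $S^sx\in B$, then $s\in A_x$ and $D_{A_x}(s)<\tau$. By Theorem \ref{main},
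\[
\mu(B)\,|Q_N|=\int|\{s\in Q_N:S^sx\in B\}|\,d\mu(x)\le C\tau^c|Q_N| .
\]
For the last assertion take $\tau=2/N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{others}]
For (i), embed $[0,1]^m$ in a torus of side $2+\max|v_i|$. Apply Corollary \ref{flows} to the translation flows in the directions $v_i$, with $P_i(t)=t^{d_i}$, $N=1$ and $\tau=c\delta^C$.

For (ii), we may assume that $r_1<\dots<r_k=1$. Indeed, if $1$ is not among the exponents, we add it and replace $A$ by $A\times\{1,\dots,M\}$. Write $r_i=d_i/d_k$ with positive integers $d_i$, and let $P_i(t)=t^{d_i}$. Consider $A':=A+[0,\frac1{10}]^k$ in the torus of side $3M$, with the coordinate flows.

Suppose that $A'$ contains a corner with $1\le t\le M^{1/d_k}$. Then $A$ contains $x,\,x+m_1\be_1,\dots,x+m_k\be_k$ with $|m_i-t^{d_i}|\le\frac1{10}$. Put $n:=m_k\ge1$. Since $y\mapsto y^{r_i}$ is $1$-Lipschitz on $[1,\infty)$, we get $|m_i-n^{r_i}|\le\frac15$. So $m_i=\lfloor n^{r_i}\rceil$, contrary to the hypothesis. Thus no point of $A'$ has a multiple return time in $[1,M^{1/d_k}]$, and Corollary \ref{flows} gives $\#A\lesssim M^{k-c}$.
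\end{proof}

\end{document}
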